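\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\qbinom}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Fr}{\mathbf{Fr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\str}{str}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Quantum Frobenius splittings and a theta basis of quantum groups}
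\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every symmetrizable Kac--Moody algebra we construct an integral biperfect basis of $U_q(\mathfrak n)$ such that, at every root of unity, the quantum Frobenius morphism and its splitting send basis elements to basis elements or to zero. The basis contains all monomials in Lusztig's tight cones, and its dual contains all quantum cluster monomials. In positive characteristic it describes the canonical Frobenius splitting of the flag variety explicitly.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathfrak g$ be a symmetrizable Kac--Moody algebra with Cartan matrix $(c_{ij})_{i,j\in I}$ and form $(\alpha_i,\alpha_j)=d_ic_{ij}$. Write $\U$ for the $\Z[q^{\pm1}]$-form of $U_q(\mathfrak n)$ generated by the divided powers $e_i^{(n)}$, and $\A$ for its graded dual.

Let $\zeta$ be any root of unity and let $l_i$ be the order of $\zeta^{2d_i}$. The form $l_il_j(\alpha_i,\alpha_j)$ is again a Cartan datum, and we mark its objects with $\sharp$. Depending on $\zeta$, its Cartan matrix can be that of $\mathfrak g$ or, for instance, that of the Langlands dual. Let $\U_\zeta$ and $\U^\sharp_\zeta$ be the specialisations at $q=\zeta$. The quantum Frobenius morphism $\Fr:\U_\zeta\to\U_\zeta^\sharp$ and its splitting $\Fr':\U^\sharp_\zeta\to\U_\zeta$ are the algebra homomorphisms with
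\begin{equation}\label{eq:Fr}
\Fr(e_i^{(n)})=e_i^{(n/l_i)},\qquad \Fr'(e_i^{(n)})=e_i^{(l_in)},
\end{equation}
where $e_i^{(n/l_i)}=0$ if $l_i\nmid n$. Lusztig \cite[Ch.~35]{Lu} constructed them under some restrictions on $\zeta$ and the Cartan datum.

McGerty \cite{Mc} realised $\Fr$ in Hall algebras and asked how it interacts with the canonical basis. Ideally both maps would send basis elements to basis elements or to zero. Baumann \cite{Ba} showed that this fails in types $A_5$ and $D_4$, and R\"ohrich \cite{Ro} found failures in every simple type other than $A_1,\dots,A_4$ and $B_2$. In the positive direction, Song \cite{So} proved that the dual maps have the ideal behaviour on quantum cluster monomials, when the order of $\zeta$ is odd and prime to all $d_i$. However, cluster monomials span $\A$ only in small rank.

We show that the ideal behaviour holds on a whole basis, for all $\mathfrak g$ and all $\zeta$ at once. Let $B(\infty)$ be the crystal of $\U$, with its ordinary and starred structures (\S\ref{sec:qg}). For a word $\bi=(i_1,\dots,i_r)$ in $I$ and $a\in\N^r$, put $e^{(a)}=e_{i_1}^{(a_1)}\cdots e_{i_r}^{(a_r)}$. For $j<k$ with $i_j=i_k$, put
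\[
\beta_{jk}(a)=a_j+a_k+\sum_{j<s<k}c_{i_ji_s}a_s .
\]

\begin{theorem}\label{thm:main}
There is a $\Z[q^{\pm1}]$-basis $\Theta=\{\st_b\mid b\in B(\infty)\}$ of $\U$, consisting of bar-invariant weight vectors and depending only on the Cartan datum, with the following properties.
\begin{enumerate}
\item[(a)] For every root of unity $\zeta$ the homomorphisms \eqref{eq:Fr} exist, and there is an injection $S:B(\infty)^\sharp\to B(\infty)$ such that
\[
\Fr'(\st^\sharp_b)=\st_{S(b)},\qquad \Fr(\st_{S(b)})=\st_b^\sharp,\qquad \Fr(\st_{b'})=0\ \text{ if } b'\notin\operatorname{im}S.
\]
The map $S$ multiplies each string coordinate of colour $i$ by $l_i$.
\item[(b)] The basis is biperfect: if $n=\varepsilon_i(b)$ and $n'=\varepsilon_i^*(b)$, then
\[
\st_b\in e_i^{(n)}\st_{\tilde e_i^{\,n}b}+e_i^{n+1}U_q(\mathfrak n),\qquad
\st_b\in \st_{(\tilde e_i^*)^{n'}b}\,e_i^{(n')}+U_q(\mathfrak n)e_i^{n'+1}.
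\]
\item[(c)] For every word $\bi$, the span $\U_\bi$ of the monomials $e^{(a)}$ is spanned by a subset of $\Theta$. If $\beta_{jk}(a)\le0$ whenever $j,k$ are consecutive occurrences of a letter, then $e^{(a)}\in\Theta$.
\item[(d)] For every Weyl group element $w$, every quantum cluster monomial of the quantum unipotent coordinate ring $\A_{q^{1/2}}(\mathfrak n(w))$ lies in the dual basis $\{\vartheta_b\}$, up to a power of $q^{1/2}$.
\item[(e)] The structure constants of the product and the coproduct are nonnegative at $q=1$. If all $d_i=1$, they lie in $\N[q^{\pm1}]$.
\end{enumerate}
\end{theorem}

By (b) and (c), $\Theta$ induces bases of all integrable highest weight modules and their Demazure submodules, as the canonical basis does. By (a), $\U_\zeta^\sharp$ is the span of a subset of $\Theta$, the map $\Fr'$ is its inclusion, and $\Fr$ is the coordinate projection. This gives the two maps a common construction with no verification of relations, in the spirit of the question raised in \cite{So}. The inequalities in (c) define Lusztig's tight monomial cone \cite{LuT}. Its monomials need not lie in the canonical basis \cite{Re}, and R\"ohrich \cite{Ro} observed that this failure occurs at the same places as the failure of Frobenius compatibility. The basis $\Theta$ removes both.

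The construction uses the Feigin homomorphisms \cite{Be} and the theta functions of Gross--Hacking--Keel--Kontsevich \cite{GHKK}, in the factorisation formalism of Kontsevich--Soibelman \cite{KS}. There are several related results. Mandel \cite{Ma} proved the Fock--Goncharov quantum Frobenius conjecture for theta functions on cluster varieties, which is the analogue of the statement on $\Fr$. Classical theta functions were shown by Fei to be biperfect for upper cluster algebras of suitable quivers; see \cite{FL} and the references there. The map $S$ is Kashiwara's similarity map \cite{KaS}. Monomial bases indexed by strings \cite{Li} are evidently compatible with \eqref{eq:Fr}, but they depend on a word and are not biperfect in general. Our main task is to show that the quantum theta functionals of all words descend to one integral biperfect basis of $\U$.

In positive characteristic we obtain the following.

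\begin{cor}\label{cor:p}
Let $\Bbbk$ be a perfect field of characteristic $p$, and let $b\mapsto pb$ multiply string coordinates by $p$. The ring $\bigoplus_\lambda V_\Bbbk(\lambda)^*$ of dual Weyl modules has a basis $\vartheta_{\lambda,b}$, indexed by the pairs with $\varepsilon_i(b)\le\langle h_i,\lambda\rangle$ for all $i$, such that $\vartheta_{\lambda,b}^p=\vartheta_{p\lambda,pb}$. The $p^{-1}$-linear map which sends $\vartheta_{p\lambda,pb}$ to $\vartheta_{\lambda,b}$ and kills the other basis elements is a Frobenius splitting compatible with all Schubert varieties.
\end{cor}

In finite type, for odd $p$ prime to all $d_i$, this is the canonical splitting, by \cite{KL} and \cite[Corollary 2]{So}. Song also expected the canonical splitting of every open Richardson variety to be its cluster splitting. We confirm this by a short separate argument (Proposition \ref{prop:rich}).

Section 2 constructs $\Theta$ and proves Theorem \ref{thm:main}. Section 3 treats the geometric statements.

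\section{The theta basis}

\subsection{Quantum tori and theta functionals}

Let $L$ be a lattice with a skew-symmetric form $\langle\cdot,\cdot\rangle:L\times L\to\frac12\Z$. Let $\cT$ be the $\mathbb Q(q^{1/2})$-algebra with basis $X^a$ ($a\in L$) and product $X^aX^b=q^{\langle a,b\rangle}X^{a+b}$. We write $[X^a]f$ for the coefficient of $X^a$ in $f$, and $[x]_+=\max(x,0)$.

A \emph{seed} is a finite linearly independent set $\bs\subset L$ of \emph{roots}, with positive integers $d_y$ ($y\in\bs$), such that the forms $m_y=\langle y,\cdot\rangle/d_y$ define a surjection $L\to\Z^{\bs}$. Let $\cG$ be the group of series $1+\sum g_nX^n$, summed over $n\in\N\bs\setminus0$. It acts by conjugation on series supported in finitely many translates of $\N\bs$. With $q_y=q^{d_y}$, set
\[
E_y=\exp\sum_{j\ge1}\frac{(-1)^{j-1}X^{jy}}{j(q_y^j-q_y^{-j})},\qquad \kappa_y=\Ad E_y .
\]
The $q$-binomial theorem gives
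\begin{equation}\label{eq:kappa}
\kappa_y^{\pm1}(X^a)=\sum_{j\ge0}\qbinom{\pm m_y(a)}{j}_{q_y}X^{a+jy}.
\end{equation}
This is $X^a$ times a rational function of $X^y$, so $\kappa_y$ also acts on the skew field of fractions of $\cT$.

For $u\in L\otimes\mathbb R$, let $\cG_{u,+}$, $\cG_{u,0}$, $\cG_{u,-}$ be the subgroups whose nonconstant terms $X^n$ have $\langle n,u\rangle$ positive, zero, negative. The middle one normalises the others. By induction on degree, every $g\in\cG$ factors uniquely as $g=g_{u,+}\,g_{u,0}\,g_{u,-}$. If $\langle n,a\rangle=0$ then $X^n$ commutes with $X^{a-n}$. Hence
\begin{equation}\label{eq:zero}
[X^a]\Ad(h)f=[X^a]f\qquad(h\in\cG_{a,0}),
\end{equation}
and $h\mapsto[X^a]\log h$ is additive on $\cG_{a,0}$.

For $n\in\N\bs\setminus0$, put $\ini_n(g)=[X^n]\log g_{n,0}$. This equals $[X^n]\log g$ plus a function of the coefficients of lower degree. So there is a unique $g_\bs\in\cG$ with
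\[
\ini_n(g_\bs)=[X^n]\sum_{y\in\bs}\log E_y\qquad\text{for all }n .
\]
It is the total wall-crossing element of the cluster scattering diagram \cite{KS}, \cite[\S1.2]{GHKK}. Define the \emph{theta functionals} and their matrix by
\[
\chi_a^\bs(f)=[X^a]\Ad\big((g_\bs)_{a,-}\big)f,\qquad C_{ab}=\chi^\bs_a(X^b)\qquad(a,b\in L).
\]

\begin{lemma}\label{le:basic}
\begin{enumerate}
\item[(a)] We have $C_{aa}=1$, and $C_{ab}=0$ unless $a-b\in\N\bs$. In particular the $\chi_a^\bs$ separate the elements of $\cT$.
\item[(b)] If $m_y(b)\ge0$ for all $y\in\bs$, then $C_{ab}=C_{ba}=\delta_{ab}$ for all $a$.
\item[(c)] If $\bar\bs\subset\bs$ and $a-b\in\N\bar\bs$, then $C_{ab}$ is the same for $\bs$ and $\bar\bs$. It depends only on the coordinates of $a-b$ in $\bar\bs$ and on $d_y$, $\langle y,z\rangle$, $\langle y,a\rangle$ for $y,z\in\bar\bs$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is clear. In (b) we have $(g_\bs)_{b,-}=1$, so $C_{ba}=\delta_{ab}$. If $C_{ab}\ne0$ and $n=a-b\ne0$, then $\langle n,a\rangle<0$, whereas $\langle n,a\rangle=\langle n,b\rangle\ge0$. For (c), discarding the terms outside $\N\bar\bs$ is a homomorphism which respects all factorisations. It therefore sends $g_\bs$ to $g_{\bar\bs}$.
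\end{proof}

\subsection{Mutations}

Fix $y\in\bs$ and write $m=m_y$. Put $\tau_y(a)=a+[-m(a)]_+y$, a bijection of $L$. The \emph{mutation} $\bs'$ of $\bs$ at $y$ consists of $-y$ and the $\tau_y(z)$ for $z\in\bs\setminus y$, with the same integers $d$. The isometry $T(a)=a-m(a)y$ acts on $\cT$. Set
\begin{equation}\label{eq:psi}
\psi_y=\kappa_{-y}^{-1}=T\kappa_y,\qquad \psi_y(X^a)=\sum_{j\ge0}\qbinom{m(a)}{j}_{q_y}X^{a-jy}.
\end{equation}
The two automorphisms of the skew field agree because, by \eqref{eq:kappa}, they agree on the $X^a$ with $m(a)\ge0$.

Choose a basis of $L$ in which the $m_z$ are among the coordinates. The corresponding monomials and the matrix with columns $z\in\bs$ form a quantum seed in the sense of \cite{BZ}, with skew-symmetrizer $(2d_z)$. Then $\psi_y(f)$ is the expansion of $f$ in the mutated quantum seed. Put
\[
\cU(\bs)=\{f\in\cT\mid\psi_z(f)\in\cT\text{ for all }z\in\bs\}.
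\]
The invariance of upper bounds \cite[Theorem 5.1]{BZ} says that $\psi_y\,\cU(\bs)=\cU(\bs')$.

The next proposition is a form of the mutation invariance in \cite[Theorem 1.24]{GHKK} and \cite{DM}. We prove it since we need the quantum skew-symmetrizable case.

\begin{prop}\label{prop:mut}
For $f\in\cU(\bs)$ and $a\in L$ we have $\chi^\bs_a(f)=\chi^{\bs'}_{\tau_y(a)}(\psi_yf)$. If $m(u)>0$, then $(g_\bs)_{u,+}=E_y\,(g_{\bs'})_{u,+}$.
\end{prop}

\begin{proof}
Consider the exponents $n=cy+\sum_{z\ne y}n_zz$ with $c\in\Z$, $n_z\in\N$ and $|n|:=\sum_{z\neq y} n_z>0$. This set is the same for $\bs$ and $\bs'$. Let $\mathcal H$ be the group of series $1+\sum h_nX^n$ on these exponents with finitely many terms for each value of $|n|$. The factorisations and the maps $\ini_n$ make sense in $\mathcal H$.

The pairs $(h^+,h^-)\in\mathcal H^2$ with $h^-=\kappa_y(h^+)$ form a group. Its Lie algebra has a topological basis consisting of $(X^n,\kappa_yX^n)$ for $m(n)\ge0$ and $(\kappa_y^{-1}X^n,X^n)$ for $m(n)<0$. Define $\ini_n$ of a pair to be $\ini_n(h^+)$ if $m(n)\ge0$ and $\ini_n(h^-)$ if $m(n)\le0$. These agree when $m(n)=0$, by \eqref{eq:zero}. The value $\ini_n$ is the $n$-th coordinate of the logarithm of the pair, plus a contribution from smaller $|\cdot|$. For each value of $|n|$, only finitely many of these contributions are nonzero. By induction on $|n|$ there is a unique pair with
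\begin{equation}\label{eq:pair}
\ini_n(h^+,h^-)=[X^n]\sum_{z\ne y}\log E_z\qquad\text{for all }n .
\end{equation}
The induction stays within the pairs supported in $\N\bs$, so $h^\pm\in\cG$.

Put $g=E_yh^+=h^-E_y$. The factor $g_{n,0}$ is $h^+_{n,0}$, $E_yh^+_{n,0}$ or $h^-_{n,0}$, according as $m(n)$ is positive, zero or negative. Hence $g=g_\bs$. Using \eqref{eq:zero} when $m(a)=0$, we get
\begin{equation}\label{eq:two}
\chi^\bs_a(f)=\begin{cases}[X^a]\Ad(h^+_{a,-})f&\text{if }m(a)\ge0,\\
[X^a]\Ad(h^-_{a,-})\kappa_yf&\text{if }m(a)\le0.\end{cases}
\end{equation}

Now apply the same construction to $\bs'$ and $-y$, for which $m$ changes sign. By \eqref{eq:psi} we have $\kappa_{-y}(Th^-)=h^+$. The pair $(Th^-,h^+)$ satisfies \eqref{eq:pair} for $\bs'$, because $\tau_y$ is the identity where $m\ge0$ and equals $T$ where $m\le0$. Since $\psi_yf=T\kappa_yf$ and $\kappa_{-y}\psi_yf=f$, formula \eqref{eq:two} for $\bs'$ gives the first assertion. Finally $g_\bs=E_yh^+$ and $g_{\bs'}=h^+E_{-y}$, which gives the second.
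\end{proof}

\subsection{Quantum groups and crystals}\label{sec:qg}

We follow the conventions of \cite{So}. The product of $\A$ is dual to the coproduct, which is multiplicative for the twisted product
\[
(x_1\otimes x_2)(x_1'\otimes x_2')=q^{-(\mathrm{wt}\,x_2,\,\mathrm{wt}\,x'_1)}x_1x_1'\otimes x_2x_2'
\]
and sends $e_i^{(n)}$ to $\sum_s q^{-d_is(n-s)}e_i^{(s)}\otimes e_i^{(n-s)}$. Over $\mathbb Q(q)$, the algebra $\A$ is generated by the functionals dual to the $e_i$.

Let $\{G(b)\}$ be the canonical basis. The ideal $e_i^nU_q(\mathfrak n)$ is spanned by the $G(b)$ with $\varepsilon_i(b)\ge n$. If $\varepsilon_i(b)=0$, then $e_i^{(n)}G(b)\equiv G(\tilde f_i^nb)$ modulo $e_i^{n+1}U_q(\mathfrak n)$ \cite[14.3.2]{Lu}. The starred structure plays the same role for right multiplication.

The \emph{string} of $b$ along a word $\bi$ has coordinates $\varepsilon_{i_k}(\tilde e_{i_{k-1}}^{\max}\cdots\tilde e_{i_1}^{\max}b)$, and is denoted by $\str(b)$. Let $B_\bi$ be the set of $b$ with $\tilde e_{i_r}^{\max}\cdots\tilde e_{i_1}^{\max}b=1$, and put $\Sigma_\bi=\str(B_\bi)\subset\N^r$. Induction on $r$ gives the following standard fact.

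\smallskip
(F1) \emph{If $G(b)$ occurs in $e^{(a)}$, then $\str(b)\ge a$ lexicographically. If $b\in B_\bi$ and $a=\str(b)$, its coefficient is $1$.}
\smallskip

Extend $\bi$ to an infinite word containing every letter infinitely often. For a finitely supported integer sequence $a$, put $\sigma_k(a)=a_k+\sum_{s>k}c_{i_ki_s}a_s$ and $\varepsilon_i^*(a)=\max_{i_k=i}\sigma_k(a)$. Let $\tilde f_i^*$ add $1$ at the first position of colour $i$ attaining this maximum. If the maximum is positive, let $\tilde e^*_i$ subtract $1$ at the last such position; then $\tilde f_i^*\tilde e_i^*a=a$. Kashiwara's embedding theorem \cite[Theorem 2.2.1]{KaD}, \cite{NZ} says:

\smallskip
(F2) \emph{The string map is injective, preserves $\varepsilon_i^*$, and commutes with $\tilde e_i^*$ and $\tilde f_i^*$.}

\subsection{Seeds attached to words}

Fix a word $\bi$ of length $r$, not necessarily reduced. Take $L=\Z^r$ with basis $\be_k$ and
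\[
\langle a,b\rangle=\tfrac12\sum_{j<k}(\alpha_{i_j},\alpha_{i_k})(a_jb_k-a_kb_j).
\]
For $f\in\A$ of weight $\nu$, define the \emph{Feigin map} by
\[
\Phi_\bi(f)=q^{(\nu,\nu)/4}\sum_{a\in\N^r}f(e^{(a)})X^a .
\]
It is an algebra homomorphism, because the coproduct of $e^{(a)}$ is
\[
\sum_{b+c=a}q^{\langle b,c\rangle-(\mathrm{wt}\,e^{(b)},\,\mathrm{wt}\,e^{(c)})/2}\,e^{(b)}\otimes e^{(c)}.
\]

To $y=\pm(\be_k-\be_j)$, where $j<k$ and $i_j=i_k=i$, we attach $d_y=d_i$. A direct computation gives $m_y=\mp\beta_{jk}$. Let $\bs_r$ consist of the vectors $\be_k-\be_j$, where $j<k$ are consecutive occurrences of a letter. The corresponding forms $\beta_{jk}$ are unitriangular, so $\bs_r$ is a seed.

We claim that $\Phi_\bi(\A)\subset\cU(\bs_r)$. The generator of weight $\alpha_i$ maps to a multiple of $\sum_{i_s=i}X^{\be_s}$. Let $y=\be_k-\be_j\in\bs_r$. Then $m_y(\be_s)\ge0$ for $s\ne j,k$, and $\psi_y(X^{\be_j}+X^{\be_k})=X^{\be_k}$. The claim follows.

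We now use a sequence of mutations of the kind familiar from double Bott--Samelson cells \cite{SW}. It has \emph{stages} $k=r,r-1,\dots,1$. Stage $k$ consists of \emph{steps} $(j,k)$, where $j$ runs downwards through the earlier occurrences of $i_k$. Before stage $k$, order the positions of each colour as follows: first those greater than $k$, decreasingly, then the others, increasingly. Step $(j,k)$ moves $k$ from just after $j$ to just before $j$. At each moment take as roots the vectors $\be_{s'}-\be_s$, where $s'$ immediately follows $s$ in the order of their colour.

\begin{lemma}
Step $(j,k)$ is the mutation at $y=\be_k-\be_j$.
\end{lemma}

\begin{proof}
We have $\tau_y(z)=z+[\beta_{jk}(z)]_+y$. The value $\beta_{jk}(\be_s)$ is $1$ for $s=j,k$, is $c_{i_ki_s}$ for $j<s<k$, and is $0$ otherwise. For a colour other than $i_k$, the positions between $j$ and $k$ form a final segment of the order. So its roots have $\beta_{jk}\le0$ and are unchanged.

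Consider the colour $i_k$. The predecessor $s$ of $j$, if any, lies outside $[j,k]$. The successor $s'$ of $k$, if any, lies between $j$ and $k$. Thus $\be_j-\be_s$ and $\be_{s'}-\be_k$ have $\beta_{jk}=1$, and they become $\be_k-\be_s$ and $\be_{s'}-\be_j$. All remaining roots have $\beta_{jk}=0$.
\end{proof}

Let $\bs_k$ be the seed reached after the stages $r,\dots,k+1$. Let $\Psi_k$ and $\rho_k$ be the corresponding composites of the maps $\psi_y$ and $\tau_y$. Proposition \ref{prop:mut} gives
\begin{equation}\label{eq:rot}
\chi_a^{\bs_r}\circ\Phi_\bi=\chi^{\bs_k}_{\rho_k(a)}\circ\Psi_k\Phi_\bi .
\end{equation}

Choose $u$ with $m_y(u)>0$ for all $y\in\bs_r$. Every root at which we mutate pairs positively with $u$. Moreover $\bs_0=-\bs_r$, so $(g_{\bs_0})_{u,+}=1$. The second part of Proposition \ref{prop:mut} therefore gives the finite product
\begin{equation}\label{eq:prod}
g_{\bs_r}=\prod_{(j,k)}E_{\be_k-\be_j},
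\end{equation}
taken from left to right in the order of the steps.

\begin{lemma}\label{le:string}
A vector $a\in\Z^r$ lies in $\Sigma_\bi$ if and only if $\rho_k(a)_k\ge0$ for $1\le k\le r$. If $a=\str(b)$ with $b\in B_\bi$, then
\[
\rho_k(a)=(\str(b_k),n_{k+1},\dots,n_r).
\]
Here $b_r=b$, $n_k=\varepsilon^*_{i_k}(b_k)$, $b_{k-1}=(\tilde e^*_{i_k})^{n_k}b_k$, and $b_k\in B_{(i_1,\dots,i_k)}$.
\end{lemma}

\begin{proof}
Both conditions imply $a_r\ge0$, so assume this. Put $i=i_r$ and extend $a$ by zeros. For $j$ of colour $i$, let $j^+$ be the next position of that colour and let $M_j=\max\{\sigma_s(a)\mid s\ge j,\ i_s=i\}$. Then $M_r=a_r$ and $M_{r^+}=0$. By its definition, $(\tilde e_i^*)^{\max}$ subtracts $M_j-M_{j^+}$ at each such $j$.

Step $(j,r)$ moves the amount $[\beta_{jr}]_+$ from position $j$ to position $r$. Initially $\beta_{jr}=\sigma_j(a)-a_r$, and each unit moved at an earlier step lowers it by $1$. Inductively, the earlier steps have moved $M_{j^+}-a_r$ units. So step $(j,r)$ moves $[\sigma_j(a)-M_{j^+}]_+=M_j-M_{j^+}$ units. Thus
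\[
\rho_{r-1}(a)=(\bar a,\varepsilon_i^*(a)),\qquad\text{where }(\bar a,0)=(\tilde e_i^*)^{\max}a .
\]
By (F2), $a\in\Sigma_\bi$ if and only if $\bar a\in\Sigma_{(i_1,\dots,i_{r-1})}$. The later stages neither use nor change the last coordinate. We conclude by induction on $r$.
\end{proof}

\subsection{Construction of the basis}\label{sec:con}

Let $C$ be the matrix of the seed $\bs_r$. For $a\in\Z^r$, define
\[
\st_a=\sum_{b\in\N^r}C_{ab}\,e^{(b)} .
\]
The sum is finite because its terms have the same weight $\nu$. For $f\in\A$ of that weight we have $\chi_a^{\bs_r}(\Phi_\bi f)=q^{(\nu,\nu)/4}f(\st_a)$.

Write $\Ad(g_{\bs_r})=\sum_n Y_n$, where the operator $Y_n$ shifts exponents by $n$. Solving the factorisation degree by degree at the level of operators shows:

\smallskip
$(\ast)$ \emph{Each homogeneous component of $\Ad((g_{\bs_r})_{a,-})$ is a noncommutative polynomial in the $Y_n$ with integer coefficients.}
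\smallskip

By \eqref{eq:kappa} and \eqref{eq:prod}, each $C_{ab}$ is therefore an integer polynomial in quantum binomial coefficients. So $\st_a$ lies in $\U$ and is bar-invariant.

\begin{prop}\label{prop:word}
We have $\st_a=0$ unless $a\in\Sigma_\bi$. The set $\Theta_\bi=\{\st_a\mid a\in\Sigma_\bi\}$ is a basis of $\U_\bi$. For $b\in B_\bi$, the element $\st_{\str(b)}-G(b)$ involves only $G(b')$ with $\str(b')>\str(b)$.
\end{prop}

\begin{proof}
By \eqref{eq:psi}, the only coordinate of an exponent which stage $k'$ can lower is the $k'$-th. So all exponents in $\Psi_k\Phi_\bi(f)$ have nonnegative $k$-th coordinate. In $\bs_k$ the position $k$ is last in its order, so all roots have nonnegative $k$-th coordinate. If $\rho_k(a)_k<0$, then Lemma \ref{le:basic}(a) and \eqref{eq:rot} give $f(\st_a)=0$ for all $f$. By Lemma \ref{le:string}, this proves the first assertion.

The matrix $C$ is unitriangular for a partial order with finite intervals. Inverting it writes each $e^{(b)}$ as a finite $\Z[q^{\pm1}]$-combination of the $\st_a$. Hence $\Theta_\bi$ spans $\U_\bi$. For nonzero $n\in\N\bs_r$ we have $a-n>a$ lexicographically. So (F1) gives the last assertion, and with it linear independence.
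\end{proof}

\begin{prop}\label{prop:sub}
If $\bi'$ is a subword of $\bi$, then $\Theta_{\bi'}\subset\Theta_\bi$.
\end{prop}

\begin{proof}
We may assume that $\bi'$ is obtained by deleting one position $p$. Identify its lattice with $\{a\mid a_p=0\}$. On Laurent polynomials whose exponents have $a_p\ge0$, let $\pi$ discard the terms with $a_p>0$. Then $\pi\Phi_\bi=\Phi_{\bi'}$.

Consider a step $(j,k)$ with $k>p$. If $j=p$, then $\pi\psi_y=\pi$ by \eqref{eq:psi}. Otherwise $\pi$ intertwines it with the corresponding step for $\bi'$. Hence $\pi\Psi_p\Phi_\bi=\Psi'\Phi_{\bi'}$, where $\Psi'$ is the composite of the stages of $\bi'$ at the positions to the right of $p$.

The seed $\bs'$ reached by these stages is $\bs_p$ without the root involving $\be_p$, if there is one. That root has $p$-th coordinate $1$. So for $a_p=0$, Lemma \ref{le:basic}(a),(c) gives
\[
\chi_a^{\bs_p}\circ\Psi_p\Phi_\bi=\chi_a^{\bs'}\circ\Psi'\Phi_{\bi'} .
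\]
By \eqref{eq:rot} for both words, every element of $\Theta_{\bi'}$ is some $\st_{a'}$ for $\bi$. Being nonzero, it lies in $\Theta_\bi$.
\end{proof}

Any two words are subwords of a third, and the $\U_\bi$ exhaust $\U$. Therefore
\[
\Theta=\bigcup_\bi\Theta_\bi
\]
is a basis of $\U$. We put $\st_b=\st_{\str(b)}$, for any word with $b\in B_\bi$.

This label is independent of the word. By the case $p=r$ of the last proof, it is unchanged when letters are appended. So we need only compare words for which $\U_\bi$ contains the whole weight space of $b$. For each of them, the transition matrix between $\Theta$ and the canonical basis in that weight is unitriangular. Such a matrix has exactly one matching of rows with columns along nonzero entries, so the two labellings agree.

\subsection{Quantum Frobenius morphisms and their splittings}\label{sec:fr}

The datum $\sharp$ has $d_i^\sharp=l_i^2d_i$ and $c^\sharp_{ij}=l_jc_{ij}/l_i$. Fix a word and define $\iota:\Z^r\to\Z^r$ by $\iota(a)_k=l_{i_k}a_k$. Then
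\begin{equation}\label{eq:iota}
\langle\iota a,\iota b\rangle=\langle a,b\rangle^\sharp,\qquad \beta_{jk}(\iota a)=l_{i_k}\beta^\sharp_{jk}(a).
\end{equation}
It follows that $\rho_k\iota=\iota\rho_k^\sharp$. By Lemma \ref{le:string},
\begin{equation}\label{eq:sat}
a\in\Sigma_\bi^\sharp\iff\iota a\in\Sigma_\bi .
\end{equation}
By \cite[34.1.2]{Lu}, for $m\in\Z$ and $n\in\N$ we have, at $q=\zeta$,
\begin{equation}\label{eq:lucas}
\qbinom{l_im}{n}_{q^{d_i}}=0\ \text{ if }l_i\nmid n,\qquad
\qbinom{l_im}{l_in}_{q^{d_i}}=\qbinom{m}{n}_{q^{d_i^\sharp}} .
\end{equation}

\begin{prop}\label{prop:block}
At $q=\zeta$ we have $C_{\iota a,\iota b}=C^\sharp_{ab}$. Moreover $C_{ab}=0$ if exactly one of $a,b$ lies in $\iota\Z^r$.
\end{prop}

\begin{proof}
Let $y=\be_k-\be_j$ have colour $i$, and consider the entry of $\kappa_y$ from $X^b$ to $X^{b+ny}$. Suppose that one of these exponents lies in $\iota\Z^r$. Since $m_y(y)=0$, \eqref{eq:iota} shows that $l_i$ divides $m_y(b)$. By \eqref{eq:lucas} the entry vanishes unless $l_i\mid n$. In that case both exponents lie in $\iota\Z^r$, and the entry is the corresponding one for the datum $\sharp$.

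By \eqref{eq:prod}, the operators $Y_n$ are thus block diagonal for the partition of $\Z^r$ into $\iota\Z^r$ and its complement. The $\iota\Z^r$-block of their sum is $\Ad(g^\sharp_{\bs_r})$. By $(\ast)$ and its analogues for the other two factors, all three factors are block diagonal. By \eqref{eq:iota} and the uniqueness of the factorisation of operators, the factors at $\iota a$ restrict to the factors of $\Ad(g^\sharp_{\bs_r})$ at $a$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of (a)]
For a word $\bi$, define linear maps between the specialisations of $\U_\bi^\sharp$ and $\U_\bi$ by
\[
\Fr'(\st_a^\sharp)=\st_{\iota a},\qquad \Fr(\st_{\iota a})=\st_a^\sharp,\qquad \Fr(\st_a)=0\ \text{ for }a\notin\iota\Z^r .
\]
We impose these formulas on the bases. By \eqref{eq:sat} and Proposition \ref{prop:word}, they then hold for all $a\in\Z^r$. The matrix $C^{-1}$ has the block form of Proposition \ref{prop:block}. Hence
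\[
\Fr'(e^{(b)})=e^{(\iota b)},\qquad \Fr(e^{(\iota b)})=e^{(b)},\qquad\Fr(e^{(b)})=0\ \text{ for }b\notin\iota\Z^r .
\]
Each $\U_\bi$ is spanned by part of $\Theta$, so its specialisation embeds in $\U_\zeta$, and likewise for $\sharp$. The last formulas show that the maps for different words are compatible, and that they glue to algebra homomorphisms satisfying \eqref{eq:Fr}. Define $S$ by $\Fr'(\st^\sharp_b)=\st_{S(b)}$. It is given by $\iota$ in the string coordinates of every word.
\end{proof}

\begin{proof}[Proof of (b)]
Choose $\bi$ beginning with $i$ such that $b\in B_\bi$. Then $\str(b)=(n,a')$, where $a'$ is the string of $\tilde e_i^nb$ along $(i_2,\dots,i_r)$. All roots of $\bs_r$ have first coordinate at most $0$. Those with first coordinate $0$ form the initial seed of the shorter word, and they pair trivially with $\be_1$. By Lemma \ref{le:basic}(a),(c), the monomials $e^{(c)}$ occurring in $\st_b$ have $c_1\ge n$, and the terms with $c_1=n$ sum to $e_i^{(n)}\st_{a'}$. This is the first congruence.

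Now choose $\bi$ ending with $i$ such that $b\in B_\bi$. By Lemma \ref{le:string}, $\rho_{r-1}(\str b)=(\bar a,n')$, where $\bar a$ is the string of $(\tilde e_i^*)^{n'}b$. All roots of $\bs_{r-1}$ have last coordinate at most $0$. Those with last coordinate $0$ form the initial seed of $(i_1,\dots,i_{r-1})$, and they pair trivially with $\be_r$. Moreover, each $\psi_y$ in stage $r$ is the identity plus terms lowering the last coordinate. By \eqref{eq:rot} and Lemma \ref{le:basic}(a),(c), the difference $\st_b-\st_{\bar a}e_i^{(n')}$ is a combination of monomials $e^{(c)}$ with $c_r>n'$.
\end{proof}

Counting dimensions against the canonical basis, we see that $e_i^nU_q(\mathfrak n)$ is spanned by the $\st_b$ with $\varepsilon_i(b)\ge n$. The same holds on the right.

\begin{proof}[Proof of (c)]
The first claim is Proposition \ref{prop:word}. Under the stated inequalities, Lemma \ref{le:basic}(b) gives $\st_a=e^{(a)}$. This element is nonzero, so it lies in $\Theta$.
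\end{proof}

\begin{proof}[Proof of (d)]
Choose a word $\bi$ whose positions $k+1,\dots,r$ form a reduced expression of $w$. Take the first $k$ letters long enough that $\U_\bi$ contains the weight space of the given cluster monomial. For $p>k$, put
\[
D_p=D(s_{i_r}\cdots s_{i_p}\varpi_{i_p},\varpi_{i_p}).
\]
We use the following facts \cite{KKKO,GY}, as stated in \cite[\S\S2.4--2.5]{So}. The minor $D_p$ is the dual canonical basis element of the unique $b$ of its weight with $\varepsilon_i(b)\le\langle h_i,\varpi_{i_p}\rangle$ for all $i$. Up to powers of $q^{1/2}$, the $D_p$ form the initial cluster of $\A_{q^{1/2}}(\mathfrak n(w))$. The index $p$ is exchangeable when its letter has a previous occurrence $p^->k$, and the corresponding entry of the skew-symmetrizer is $2d_{i_p}$.

By (b) and unitriangularity, $D_p=\vartheta_b$. With the starred structure, $b$ is an extremal element of $B(\varpi_{i_p})$. Lemma \ref{le:string} therefore gives $\rho_k(\str b)=a(p)$, where
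\[
a(p)_s=\langle h_{i_s},s_{i_{s-1}}\cdots s_{i_p}\varpi_{i_p}\rangle\ \ (s\ge p),\qquad a(p)_s=0\ \ (s<p).
\]
The quantity $a(p)_s+\sum_{t<s}c_{i_si_t}a(p)_t$ equals $\delta_{i_si_p}$ for $s\ge p$, and $0$ for $s<p$. Subtracting two such values shows that $\beta_{ts}(a(p))=1$ if $t<p\le s$ and $i_s=i_p$, and that $\beta_{ts}(a(p))=0$ otherwise. Each root of $\bs_k$ is either supported in the first $k$ positions or of the form $\be_t-\be_s$ with $t<s$. So $m_y(a(p))\ge0$ for all $y\in\bs_k$. By \eqref{eq:rot} and Lemma \ref{le:basic}(a),(b),
\[
\Psi_k\Phi_\bi(D_p)\in q^{\Z/2}X^{a(p)} .
\]
The $a(p)$ form a basis of the sublattice supported in the positions greater than $k$. For exchangeable $p$, the root $y_p=\be_{p^-}-\be_p$ of $\bs_k$ satisfies $m_{y_p}(a(p'))=\delta_{pp'}$.

Let $z_p$ be the $p$-th column of the exchange matrix, read in this basis. The variable obtained by mutation at $p$ maps to $q^cX^{v+z_p}+q^{c'}X^v$, where both exponents have $m_{y_p}=-1$. This element lies in $\cU(\bs_k)$, while $\psi_{y_p}$ of either term alone is not a Laurent polynomial. Hence $z_p\in\Z y_p$. The skew-symmetrizer forces $z_p=y_p$, and then \eqref{eq:psi} forces $c=c'$.

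Thus the mutations of $\A_{q^{1/2}}(\mathfrak n(w))$ are induced by the mutations of $\bs_k$ at the corresponding roots, up to scalars in $q^{\Z/2}$. Our cluster monomial therefore becomes an element $q^cX^v\in\cU(\bs)$ for some seed $\bs$ obtained from $\bs_k$ by mutations. Membership in $\cU(\bs)$ forces $m_y(v)\ge0$ for all $y\in\bs$. By Lemma \ref{le:basic}(b) and Proposition \ref{prop:mut}, the cluster monomial pairs nontrivially with exactly one element of $\Theta$, and the value is a power of $q^{1/2}$.
\end{proof}

\begin{proof}[Proof of (e)]
We use the positivity of broken lines. It is proved at $q=1$ in \cite[Theorems 1.13 and 3.5]{GHKK}, and for skew-symmetric quantum seeds in \cite{DM}. The specialisation of \eqref{eq:prod} at $q=1$ is the classical wall-crossing automorphism, since its proof applies equally to the Poisson torus. In both settings there are series $\vartheta_{+,a}$ such that, for generic $u$, the series $\Ad((g_{\bs_r})_{u,-})\vartheta_{+,a}$ is a sum over broken lines ending at $u$ and has nonnegative coefficients. For $u$ close to $a'$, a broken line with final exponent $a'$ cannot bend, so the coefficient of $X^{a'}$ is $\delta_{aa'}$.

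By \eqref{eq:zero}, $\chi^{\bs_r}_{a'}$ can be computed to any given order at such a point $u$. So the $\vartheta_{+,a}$ are dual to the theta functionals. Hence $\Phi_\bi(\vartheta_b)=\vartheta_{+,\str b}$ for $b\in B_\bi$, up to a power of $q^{1/2}$. For a long enough word, each structure constant of $\A$ is therefore, up to such a power, a coefficient in a product of two nonnegative series.

For the product of $\U$, concatenate two words and remove the roots which cross the junction. By Lemma \ref{le:basic}(c), the functional of the remaining seed at $(a,a')$ corresponds to $\st_a\st_{a'}$. To any given order it is computed from $g_{\bs_r}$ at a generic point near $(a,a')+Nv$. Here $N\gg0$, and $m_y(v)$ is positive on the removed roots and zero on the others. So $\vartheta_b(\st_a\st_{a'})$ is nonnegative as well.
\end{proof}

\begin{remark}
We do not prove that $\Theta$ is stable under the anti-automorphism $*$ fixing the $e_i$. The elements $(\st_{b^*})^*$ also satisfy (a) and (b), because $S$ commutes with $*$ by Lemma \ref{le:string} and \eqref{eq:iota}. So after inverting $2$, the elements $\frac12(\st_b+(\st_{b^*})^*)$ form a $*$-stable basis satisfying (a) and (b). At $q=1$ it is a basis of canonical type in the sense of \cite{Ba}.
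\end{remark}

\section{Frobenius splittings of flag varieties}

\subsection{The splitting in the theta basis}

\begin{proof}[Proof of Corollary \ref{cor:p}]
The proof of Theorem \ref{thm:main}(a) uses only \eqref{eq:lucas}. By Lucas' theorem, these identities hold over $\mathbb F_p$ with $q=1$ and all $l_i=p$. In this case $\U^\sharp$ and $\U$ have the same specialisation and the same basis.

Let $F$ and $\varphi$ be the maps on $\mathbb F_p\otimes\A$ dual to $\Fr$ and $\Fr'$. Then $F(\vartheta_b)=\vartheta_{pb}$, while $\varphi$ sends $\vartheta_{pb}$ to $\vartheta_b$ and kills the other basis elements. The Feigin maps are ring homomorphisms to polynomial rings, and together they are injective. They turn $F$ into $X^a\mapsto X^{pa}$. They turn $\varphi$ into the map sending $X^{pa}$ to $X^a$ and the other monomials to $0$. So $F$ is the $p$-th power map and $\varphi$ is a Frobenius splitting. We extend $\varphi$ to $\Bbbk$ semilinearly.

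Let $P$ be the weight lattice. The ring $\bigoplus_\lambda V_\Bbbk(\lambda)^*$ is the subring of $(\Bbbk\otimes\A)\otimes\Bbbk[P]$ whose $\lambda$-component is the annihilator of all $e_i^{(n)}\U$ with $n>\langle h_i,\lambda\rangle$. By Theorem \ref{thm:main}(b), it has the stated basis $\vartheta_{\lambda,b}=\vartheta_b\otimes e^\lambda$. Since $\varepsilon_i(pb)=p\,\varepsilon_i(b)$, it is preserved by the tensor product of $\varphi$ with the monomial splitting of $\Bbbk[P]$.

The ideal of a Schubert variety is the annihilator of $\U_\bi$ for a reduced word $\bi$. It is spanned by the $\vartheta_{\lambda,b}$ with $b\notin B_\bi$, so it is preserved by \eqref{eq:sat}.
\end{proof}

\subsection{Open Richardson varieties}

Assume now that $\mathfrak g$ has finite type and that $\Bbbk$ is algebraically closed. The canonical splitting of the flag variety compatibly splits all Richardson varieties \cite[Theorem 4.1.15]{BK}. Each Richardson variety $Z$ is normal, and its boundary $\partial Z$ is an anticanonical divisor \cite[\S4 and Lemma 5.4]{KLS}. The open Richardson variety $Z\setminus\partial Z$ is smooth.

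\begin{prop}\label{prop:rich}
On every open subset of $Z\setminus\partial Z$ isomorphic to a torus, the canonical splitting sends $x^{pa}$ to $x^a$ and kills all other Laurent monomials. In particular, it is the cluster splitting of any cluster structure on $Z\setminus\partial Z$ over $\Bbbk$.
\end{prop}

\begin{proof}
On the smooth locus of $Z$, the splitting $\varphi$ is given by a section of $\omega^{1-p}$ \cite[\S1.3]{BK}. This section vanishes to order at least $p-1$ along each compatibly split divisor. Its divisor minus $(p-1)\partial Z$ is therefore effective and linearly trivial. Since $Z$ is normal and projective, this difference is zero. So the section has no zeros on $Z\setminus\partial Z$.

On a torus, the monomial splitting $\varphi_0$ is also given by a nowhere vanishing section. Hence $\varphi(f)=\varphi_0(uf)$ for a unit $u=cx^m$. The equality $\varphi(1)=1$ forces $m=0$ and $c=1$.
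\end{proof}

\end{document}
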